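\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\tO}{\widetilde O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\rr}{\mathsf r}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

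\begin{document}

\title[Bound trains of envelope solitons on deep water]{The mean flow attraction and exponentially long-lived bound trains of envelope solitons on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Narrow-band gravity waves of steepness $\ep$ on deep water are described for times of order $\ep^{-2}$ by the focusing cubic Schr\"odinger equation. In that equation solitons of opposite phase repel, and there is no standing wave with more than one hump. We show that the full 2d water wave equation behaves differently. For every $N\ge2$ and every small $\ep$ it has a finite energy solution made of $N$ envelope solitons of alternating sign, which travel together with fixed shapes and distances for a time $e^{c/\ep}$. The solitons are held together by the mean flow that they induce, and we compute their distances. The proof needs no stability of the train. It rests on an estimate for solutions of the inhomogeneous linearized equation that vanish at both ends of a time interval, with a constant polynomial in the length of the interval.
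\end{abstract}

\maketitle

\section{Introduction}

We consider a two dimensional ideal fluid of infinite depth, in irrotational motion under unit gravity and without surface tension. If the fluid occupies the region $y<\eta(x,t)$ and $\phi$ is its velocity potential, then
\begin{equation}\label{euler}
\begin{cases}
\Delta\phi=0&\text{for }y<\eta,\qquad \nabla\phi\to0\text{ at infinity},\\
\eta_t+\phi_x\eta_x=\phi_y&\text{for }y=\eta,\\
\phi_t+\frac12|\nabla\phi|^2+\eta=0&\text{for }y=\eta.
\end{cases}
\end{equation}
This problem is locally well-posed in Sobolev spaces \cite{wu}. Data that are small in weighted spaces give global solutions which disperse \cite{ip,ad}. Data of size $\delta$ in an unweighted Sobolev space give solutions for a time of order at least $\delta^{-4}$ \cite{zheng}.

Zakharov \cite{za} found that the envelope of a wave packet of steepness $\ep$ and length $\ep^{-1}$ formally obeys the focusing cubic Schr\"odinger equation (NLS). Totz \& Wu \cite{tw} and Ifrim \& Tataru \cite{it} justified this for times of order $\ep^{-2}$. The next correction was derived by Dysthe \cite{dy}. It contains a nonlocal term, which comes from the mean flow under the packet.

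The NLS has solitons, and computations and experiments show that the corresponding wave groups live for a very long time \cite{dz,sl}. It also has oscillating bound states of solitons, which have no binding energy \cite{zs}. Kachulin, Dremov \& Dyachenko \cite{kdd} and Gelash, Dremov, Mullyadzhanov \& Kachulin \cite{ge} computed solutions of \eqref{euler} in which two wave groups stay together for about $10^5$ wave periods. The theoretical description of such complexes is listed as an open question in \cite{ge}, where it is studied by numerical perturbation theory. This leads to a basic question. Does \eqref{euler} itself have bound states of several envelope solitons that last far beyond the NLS time scale?

To our knowledge no rigorous result of this kind is available. The closest ones are of two types. Groves \& Schneider \cite{gs} constructed modulating pulses on exponentially long domains for a class of quasilinear wave equations, by spatial dynamics. Ming, Rousset \& Tzvetkov \cite{mrt} constructed multi-solitons for water waves with surface tension in finite depth. Those are built from exact solitary waves, and they move apart.

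In this paper we answer the question affirmatively, for any number of solitons. For each $N\ge2$ we construct a finite energy solution of \eqref{euler} with
$$
\eta(x,t)\approx\ep\sum_{j=1}^N(-1)^j\sech\big(\sqrt2\,(\ep(x-t/2)-\sigma_j)\big)\cos\big(x-(1+\ep^2/4)t\big),\qquad 0\le t\le e^{c/\ep}.
$$
The positions $\sigma_j$ do not depend on time, and the solution is periodic in the moving frame up to an exponentially small error. These states have no counterpart in the NLS. The precise statement is Theorem~\ref{main}.

\subsection{The ideas of the proof}
Two solitons of opposite phase at distance $d$ repel with a force of order $e^{-\sqrt2d}$ \cite{ks,go}. Dysthe's term adds an attraction of order $\ep d^{-3}$. The two balance when $d$ is of order $\log(1/\ep)$. Binding by a long range force is familiar in other media, see for instance \cite{lns}. We obtain the balance from \eqref{euler} by a Lyapunov--Schmidt reduction in the manner of \cite{fw}. The outcome is a profile, periodic in the moving frame, that solves \eqref{euler} up to an exponentially small error.

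The main difficulty is to find an exact solution near this profile. Gronwall's inequality reaches only polynomial times, and we do not know that the profile is linearly stable. We therefore leave the initial data free and look for a right inverse of the linearized operator. By duality it is enough to estimate functions that vanish at both ends of the time interval.

If that estimate failed, a Fourier transform in time would give an approximate Floquet mode. Differentiating in the frequency would show that the symplectic (Krein) form almost vanishes on this mode. We prove that there is no such mode. Its radiating part is removed by Hardy's inequality on the Fourier side, as in Agmon \cite{ag}, and by the absence of three-wave resonances. What remains solves a linearized NLS. The most delicate modes are the slow oscillations of the distances and of the phases. They have opposite Krein signs and, at leading order, the same frequencies, as in the complex Toda chain of \cite{gkue}. The mean flow separates these frequencies by a relative amount $1/\log(1/\ep)$, and this is enough.

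High frequencies are slower than the train, so they are controlled by a monotone weight that moves with it. This is a form of Alinhac's ghost weight \cite{al}. A Nash--Moser iteration with an approximate inverse, as in \cite{ze}, finishes the proof.

\subsection{Outline of the paper}
In \S\ref{structure} we derive the envelope equation and the forces between solitons, and we construct the profile. The existence theorem is stated in \S\ref{statement} and proved in \S\ref{proof}. Appendix~\ref{iden} contains the identities, and Appendix~\ref{ineq} the inequalities, that we use.

\subsection{Conventions}
The number $N\ge2$ is fixed, and $\ep$ is sufficiently small. Constants may depend on $N$ and on regularity indices, but not on $\ep$ or on time. We set
$$
\ell=\log(1/\ep),\quad \rr=e^{-1/(10\ep)},\quad \omega=1+\ep^2/4,\quad \nu=\omega-1/2,\quad G(\sigma)=\sech(\sqrt2\sigma).
$$
We write $\tO(x)$ for a quantity of size at most $C\ell^Cx$, and $\oo$ for a quantity of size $O(\ep^c)$ with some fixed $c>0$. The operator $\HH$ has symbol $-i\sgn k$, and $|D|=\partial_\al\HH$. The function $\chi$ is smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-\frac18,\frac18]$, and support in $[-\frac14,\frac14]$.

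\section{The main results on the structure of the envelope equation}\label{structure}

We use the Riemann mapping variable $\al$, cf. \cite{dksz,wu}. The position of the surface and the complex potential are the boundary values of functions holomorphic in the lower half plane:
$$
Z=X+iY=\al+\HH Y+iY,\qquad Q=\psi+iS=\HH S+iS.
$$
Let $u=(Y,S)$, $R=Q_\al/Z_\al$ and $J=|Z_\al|^2$. Then \eqref{euler} reads $\Phi(u)=0$, where
\begin{equation}\label{Phi}
\Phi_1=Y_tX_\al-X_tY_\al+S_\al,\qquad \Phi_2=\Re(Q_t-RZ_t)+\tfrac12|R|^2+Y.
\end{equation}

A \emph{profile} is a function
$$
f=\sum_{n\in\mathbb Z}f_n(\sigma)e^{in\theta},\qquad \sigma=\ep(\al-t/2),\quad\theta=\al-\omega t.
$$
Equivalently, $f$ is invariant under $(t,\al)\mapsto(t+\tau,\al+\tau/2)$, where $\tau=2\pi/\nu$. Let $K$ be the variable dual to $\sigma$, and put $\kappa=\ep K$ and $k=n+\kappa$. On profiles, $\partial_\al=ik$ and $\partial_t=-i(\omega n+\kappa/2)$. We identify multipliers with their symbols, and $\chi$ alone means $\chi(\kappa)$. We use the Banach algebras with norms
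$$
\nm{A}_{\BB_m}=\big\|\ip K^me^{|K|}(|\hat A|+|\partial_K\hat A|)\big\|_{L^2}\quad(m\ge1),\qquad
\nm f_{\BB^r}=\sum_n\ip n^r\nm{f_n}_{\BB_3}.
$$
The integer $r$ is fixed, and larger than any number of derivatives used below. If $f\in\BB^r$, then $\ip\sigma\partial^jf\in L^2\cap L^\infty$ for $|j|\le r$. We have $G\in\BB_m$, because $G$ is holomorphic for $|\Im\sigma|<\pi/(2\sqrt2)$ and $\pi/(2\sqrt2)>1$.

\subsection{The envelope equation}
For $|\kappa|\le\frac12$ we have $\partial_t=-\mathsf c\,\partial_\al$ and $\HH\partial_t=-\mathsf c|k|$, where $\mathsf c=(\omega n+\kappa/2)/k$. In particular $\mathsf c=\frac12$ for $n=0$. Let $Y$ be a real profile with spectrum in $|\kappa|\le\frac14$. Since $\Phi_1=(YX_\al)_t-(YX_t)_\al+S_\al$, the equation $\Phi_1=0$ is solved exactly by
\begin{equation}\label{S}
S_n=\mathsf cY_n+(ik)^{-1}(X_tY_\al-Y_t|D|Y)_n\quad(n\ne0),\qquad S_0=(\tfrac12YX_\al+YX_t)_0 .
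\end{equation}
With this choice,
$$
\Phi_2=\mathsf dY+\mathcal N(Y),\qquad \mathsf d=1-\mathsf c^2|k|,
$$
where $\mathcal N$ is at least quadratic. We extend $\mathcal N$ to all small $Y\in\BB^r$ by replacing $\kappa$, in each of its symbols, with the nearest point of $[-\frac12,\frac12]$. These symbols are Lipschitz in $\kappa$. Hence $\mathcal N:\BB^r\to\BB^{r-1}$ is a power series that converges on a ball independent of $\ep$.

Write $Y=\ep\Re(Ae^{i\theta})+Y^\perp$, with $Y^\perp_{\pm1}=0$. For $n\neq\pm1$ we have $|\mathsf d|\gtrsim\ip n$ on the support of $\chi$. So the equations
$$
\mathsf dY_n+\chi\mathcal N(Y)_n=0,\qquad n\ne\pm1,
$$
with $Y^\perp$ supported in $|\kappa|\le\frac14$, determine $Y^\perp$ by contraction. It is a power series in $\ep A,\ep\bar A$ that begins with quadratic terms. For $n=1$ we have $-4\ep^{-2}(1+\kappa)\mathsf d=K^2+\ep K+2+\ep^2/4$. We define
\begin{equation}\label{F}
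\mathcal F(A)=-8\ep^{-3}(1+\kappa)(\mathsf dY+\chi\mathcal N)_1
=(K^2+\ep K+2+\tfrac{\ep^2}4)A-8\ep^{-3}(1+\kappa)\chi\mathcal N_1 .
\end{equation}
The next proposition is a stationary form of Dysthe's expansion \cite{dy}, with an error bound.

\begin{proposition}\label{envelope}
Let $\mathcal F_0(A)=-A''+2A-4|A|^2A$. There are real constants $c_1,c_2$ such that, for $\nm A_{\BB_3}=\tO(1)$,
\begin{equation}\label{dysthe}
\mathcal F(A)=\mathcal F_0(A)+4\ep A|D_\sigma||A|^2+i\ep\big(-A'+c_1|A|^2A'+c_2A^2\bar A'\big)+\tO(\ep^2)
\end{equation}
in $\BB_1$. The same bound holds for each Fr\'echet derivative of the remainder.
\end{proposition}

\begin{proof}
By invariance under shifts of $\theta$, the coefficient $\mathcal N_1$ is $\ep^3$ times a cubic form in $(A,A,\bar A)$, plus $\tO(\ep^5)$. The cubic form is made of finitely many products and multipliers. Expand each multiplier to first order at $\kappa=0$, $\omega=1$. The error and its $K$-derivative are $O(\ep^2\ip K^2)$, which is acceptable from $\BB_3$ to $\BB_1$.

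At order zero the equations act pointwise in $\sigma$, and $\partial_t=-\partial_\al$. Then
\begin{equation}\label{frozen}
Q_\al=Z_\al-1=-Z_t,\qquad R=1-1/Z_\al,\qquad \Phi_2=\frac1{2J}-\frac12+Y .
\end{equation}
Take $Y=\mathsf a\cos\theta+y_0+y_2\cos2\theta+\cdots$, with $y_0,y_2=O(\mathsf a^2)$. Then $1/Z_\al=1-\mathsf ae^{-i\theta}+(\mathsf a^2-2y_2)e^{-2i\theta}+\cdots$, and
$$
\Phi_2=(y_0+\tfrac12\mathsf a^2)+(\mathsf a^2-y_2)\cos2\theta+\mathsf a(2y_2-\mathsf a^2)\cos\theta+\cdots.
$$
Therefore
\begin{equation}\label{stokes}
y_0=-\tfrac12\mathsf a^2,\qquad y_2=\mathsf a^2,
\end{equation}
and the first harmonic is $\mathsf a^3\cos\theta$. This gives $\mathcal F_0$.

At first order, the smooth symbols contribute cubic terms with one derivative. Their coefficients are purely imaginary, because $\mathcal F$ commutes with $A\mapsto\bar A(-\,\cdot)$.

The only nonsmooth symbol is $|\kappa|$, at $n=0$. In \eqref{Phi}, and in \eqref{S} for $n\ne0$, the nonlinear terms contain only derivatives of $Y$ and $S$. So at this order $|\kappa|$ enters through
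$$
x_1=(X_\al-1)_0=|D|Y_0,\qquad x_2=(X_t)_0=-\tfrac12|D|Y_0,\qquad x_3=(\psi_\al)_0=|D|S_0 .
$$
Let $Y^c=\ep\Re(Ae^{i\theta})$. On the first harmonic, $\psi_\al=-X_t=Y^c$ at leading order. By \eqref{S}, $S$ acquires the term $(x_1+x_2)Y^c$, so $\psi_t$ acquires $-(x_1+x_2)Y^c$. The quadratic terms $-\psi_\al X_t+\frac12\psi_\al^2$ of $\Phi_2$ contribute $(2x_3-x_2)Y^c$. As $x_1+2x_2=0$, the total is $2x_3Y^c$.

Finally, \eqref{S} and \eqref{stokes} give $S_0=(-\frac14+\frac14-\frac12)\ep^2|A|^2$ at leading order. Hence $2x_3=-\ep^3|D_\sigma||A|^2$, and \eqref{dysthe} follows from \eqref{F}.
\end{proof}

\subsection{The forces between solitons}
Let $\mathbf p=(\sigma_1,\dots,\sigma_N,\gamma_1,\dots,\gamma_N)$ and $d_j=\sigma_{j+1}-\sigma_j$. We assume $|\sigma_j|\le N\ell$ and $e^{-\sqrt2d_j}\le\ep$. Let $\partial_i$ be the derivative in the $i$th component of $\mathbf p$, and put
$$
G_j=G(\cdot-\sigma_j),\qquad A_j=(-1)^je^{i\gamma_j}G_j,\qquad A^{\mathbf p}=\sum_jA_j,\qquad E_i=\partial_iA^{\mathbf p}.
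$$
The interaction energy is
\begin{equation}\label{W}
\mathcal W(\mathbf p)=8\sqrt2\sum_{j<N}e^{-\sqrt2d_j}\cos(\gamma_{j+1}-\gamma_j)+\ep\sum_{i<j}I(\sigma_j-\sigma_i),
\end{equation}
where $I(d)=2\ip{|D_\sigma|G^2,G^2(\cdot-d)}$. The kernel of $|D|$ is $-1/(\pi x^2)$ away from $0$, and $\int G^2=\sqrt2$. So as $d\to\infty$,
\begin{equation}\label{I}
I'(d)\sim\frac8{\pi d^3},\qquad I''(d)\sim-\frac{24}{\pi d^4}.
\end{equation}

\begin{proposition}\label{forces}
There are $A(\mathbf p)\in\BB_3$ and $\beta(\mathbf p)\in\mathbb R^{2N}$, smooth in $\mathbf p$, such that
\begin{equation}\label{LS}
\mathcal F(A)=\chi\sum_i\beta_iE_i,\qquad A=A^{\mathbf p}+\tO(\ep),\qquad
\nm{E_i}_{L^2}^2\,\beta_i=\partial_i\mathcal W+\tO(\ep^2).
\end{equation}
Both expansions may be differentiated in $\mathbf p$. The construction commutes with translations, phase rotations and $A\mapsto\bar A(-\,\cdot)$.
\end{proposition}

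\begin{proof}
We seek $A=A^{\mathbf p}+f$ with $\Re\ip{f,E_i}=0$ for all $i$. The real linear map
$$
(f,\beta)\mapsto\Big(\mathcal F_0'(A^{\mathbf p})f-\sum\beta_iE_i,\ (\Re\ip{f,E_i})_i\Big)
$$
from $\BB_3\times\mathbb R^{2N}$ to $\BB_1\times\mathbb R^{2N}$ is a compact perturbation of an invertible map. We claim that it has an inverse of norm $\tO(1)$.

Pairing with the $E_i$ and using \eqref{coercive} bounds $|\beta|+\nm f_{H^2}$ by the image of $(f,\beta)$. Commuting with $\sigma$ bounds $\nm{\sigma f}_{H^2}$, with the loss of a factor $\ell$. This controls the $\BB_3$ norm on any bounded set $|K|\le K_0$. For $|K|>K_0$, divide the equations for $f$ and $\sigma f$ by $2+K^2$. The potentials $V$ in $\mathcal F_0'(A^{\mathbf p})$ satisfy $\nm{\ip Ke^{|K|}\hat V}_{L^1}\le C$, so their contribution is absorbed for a large fixed $K_0$. This proves the claim.

We have $\mathcal F_0(A^{\mathbf p})=-4(|A^{\mathbf p}|^2A^{\mathbf p}-\sum|A_j|^2A_j)=\tO(\ep)$ in $\BB_1$, and $(1-\chi)E_i$ is exponentially small there. By Proposition~\ref{envelope}, the contraction principle gives a locally unique solution $(f,\beta)=\tO(\ep)$. Uniqueness gives the symmetries.

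Now take the real inner product of the equation with $E_i$, where $E_i$ belongs to the $j$th soliton. The operator $\mathcal F_0'(A^{\mathbf p})$ is symmetric and maps $E_i$ to $\tO(\ep)$. So $f$ contributes $\tO(\ep^2)$. Up to $\tO(\ep^2)$, the term $\mathcal F_0(A^{\mathbf p})$ contributes
$$
-4\,\partial_i\sum_\pm\Re\int|A_j|^2A_j\bar A_{j\pm1}.
$$
Since $\int G^3e^{\sqrt2\sigma}=\sqrt2$, we have $\int G^3G(\cdot-d)=2\sqrt2e^{-\sqrt2d}+O(e^{-2\sqrt2d})$. This gives the first sum in \eqref{W}. The nonlocal term in \eqref{dysthe} contributes $\ep\,\partial_i\ip{|D_\sigma||A^{\mathbf p}|^2,|A^{\mathbf p}|^2}$, which gives the second sum.

For $A=G$, the last explicit term in \eqref{dysthe} is imaginary and odd. It is therefore orthogonal to $G'$ and to $iG$ in the real inner product, and for $A=A^{\mathbf p}$ it contributes $\tO(\ep^2)$. All these bounds are unchanged by differentiation in $\mathbf p$, since the derivatives of $A_j$ decay like $A_j$.
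\end{proof}

By \eqref{F} and \eqref{LS}, $A(\mathbf p)$ has spectrum in $|\kappa|\le\frac14$. The corresponding profile $u(\mathbf p)=(Y,S)$ thus satisfies
\begin{equation}\label{residual}
\Phi_1=0,\qquad \Phi_2=(1-\chi)\mathcal N(Y)-\frac{\ep^3}4\sum_i\beta_i\Re\Big(e^{i\theta}\frac{\chi}{1+\kappa}E_i\Big).
\end{equation}
The term $(1-\chi)\mathcal N(Y)$ has spectrum in $|K|\ge1/(8\ep)$. It is therefore $O(e^{-1/(9\ep)})$ in the Sobolev norms used below, with or without the weight $\ip\sigma$. The same holds for its $\mathbf p$-derivatives.

\begin{theorem}\label{profile}
There is $\mathbf p$ with $\beta(\mathbf p)=0$, $\sigma_{N+1-j}=-\sigma_j$, $\gamma_{N+1-j}=-\gamma_j=\tO(\ep)$ and
\begin{equation}\label{spacing}
e^{-\sqrt2d_j}=\big(1+o(1)\big)\frac{\sqrt2\,\ep}{\pi\ell^3}\sum_{i\le j<l}\frac1{(l-i)^3}.
\end{equation}
At this point $\mathcal W''=\diag(2\mathsf K_1,-\mathsf K_2)+\tO(\ep^2)$, where the symmetric $N\times N$ matrices $\mathsf K_1,\mathsf K_2$ have the following properties. The kernel of each is spanned by $\mathbf 1=(1,\dots,1)$. Their other eigenvalues are comparable to $\ep\ell^{-3}$. The nonzero eigenvalues of $\mathsf K_1$ are at distance $\gtrsim\ep\ell^{-4}$ from those of $\mathsf K_2$.
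\end{theorem}

\begin{proof}
Restrict to $\mathbf p$ with $\sigma_{N+1-j}=-\sigma_j$ and $\gamma_{N+1-j}=-\gamma_j$. Then $A(-\sigma)=(-1)^{N+1}\bar A(\sigma)$, and $\beta$ has the same antisymmetry as $\mathbf p$. As coordinates take $x_j=\ep^{-1}\ell^3e^{-\sqrt2d_j}$ and $\varphi_j=\gamma_{j+1}-\gamma_j$, for $j\le N/2$.

The vector $\beta$ vanishes if, for each $j\le N/2$, its position components and its phase components over the solitons $j+1,\dots,N$ both sum to zero. Up to positive factors and errors $\tO(\ep^2)$, these sums are $\partial\mathcal W/\partial d_j$ and $\partial\mathcal W/\partial\varphi_j$, where $\mathcal W$ is viewed as a function of all $N-1$ gaps and phase differences. Multiply them by $\ell^3/\ep$. By \eqref{I} they converge, locally uniformly in $x_j>0$ and $\varphi_j$, to
$$
-16x_j\cos\varphi_j+\frac{16\sqrt2}\pi\sum_{i\le j<l}(l-i)^{-3}\qquad\text{and}\qquad-8\sqrt2\,x_j\sin\varphi_j .
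$$
The limit map has a nondegenerate zero with $\varphi=0$. Brouwer's degree gives a zero of $\beta$ that satisfies \eqref{spacing}, and the phase equations then give $\varphi_j=\tO(\ep)$.

The Hessian has the stated form with $\mathsf K_1=\mathsf K_2-\mathsf K_3$, where
$$
\ip{\mathsf K_2y,y}=8\sqrt2\sum_je^{-\sqrt2d_j}|y_{j+1}-y_j|^2,\qquad
\ip{\mathsf K_3y,y}=-\frac\ep2\sum_{i<j}I''(\sigma_j-\sigma_i)|y_i-y_j|^2 .
$$
The matrix $\ep^{-1}\ell^3\mathsf K_2$ converges to a tridiagonal matrix whose off-diagonal entries are nonzero. The eigenvalues of that matrix are simple. So the gaps in the spectrum of $\mathsf K_2$ are comparable to $\ep\ell^{-3}$. By \eqref{I}, on $\mathbf 1^\perp$ the matrix $\mathsf K_3$ lies between two positive multiples of $\ep\ell^{-4}$. By the min-max principle, subtracting it lowers each nonzero eigenvalue by an amount of that order, which is much less than the gaps.
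\end{proof}

From now on $\mathbf p$ is this point, $u_*=u(\mathbf p)$ and $A_*=\sum(-1)^jG_j$. The profile $u_*$ is even under the reflection
\begin{equation}\label{reflect}
(\sigma,\theta)\mapsto(-\sigma,(N+1)\pi-\theta).
\end{equation}

\subsection{The linearized operator}
By Appendix~\ref{iden}, in the variables $(\zeta,w)=\mathcal M(u)\dot u$ the linearization of $\Phi$ is
\begin{equation}\label{L}
\LL(\zeta,w)=\big(\zeta_t+(b\zeta)_\al-|D|w,\ \ w_t+bw_\al+a\zeta\big),
\end{equation}
up to terms that vanish with $\Phi(u)$. Let $\LL_*$ be this operator with the coefficients $b_*,a_*$ given by the pointwise formulas \eqref{ba} at $u_*$.

In the setting of \eqref{frozen}, these formulas give $b=1-1/J$ and $Ja=X_\al+\Im R_\al-\Im(\bar RR_\al)$. By \eqref{stokes}, $b=2Y+O(\mathsf a^3)$ and $Ja=1+\mathsf a^2+O(\mathsf a^3)$. Hence, in $\BB^{r-2}$,
\begin{equation}\label{coeff}
\begin{aligned}
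b_*&=2\ep A_*\cos\theta+\ep^2A_*^2(2\cos2\theta-1)+\ep^2b^\flat+\tO(\ep^3),\\
a_*&=1-2\ep A_*\cos\theta+\ep^2A_*^2(2-2\cos2\theta)+\ep^2a^\flat+\tO(\ep^3),
\end{aligned}
\end{equation}
where $b^\flat,a^\flat=\tO(1)$ contain only the harmonics $\pm1$.

Let $\mu\in\mathbb R$, and let $U=(\zeta,v)$ be a complex profile. Write $\LL_*\big(e^{-i\mu t}(\zeta,-iv)\big)=e^{-i\mu t}(f_1,f_2)$. Then $(f_2,-if_1)=\PP_\mu U$, where
\begin{equation}\label{P}
\PP_\mu=M+B,\quad
M=\begin{pmatrix}1&-\Omega\\-\Omega&|k|\end{pmatrix},\quad
B=\begin{pmatrix}a_*-1&b_*k\\kb_*&0\end{pmatrix},\quad\Omega=\mu+\omega n+\frac\kappa2 .
\end{equation}
This operator is symmetric for the norm $\nm U^2=\sum_n\nm{U_n}^2_{L^2(d\sigma)}$. Also $\PP_\mu=\PP_0-\mu\sJ$, where $\sJ(\zeta,v)=(v,\zeta)$. We use the weighted norm
$$
\nm U_\sharp^2=\sum_n\int\ip k^8\big(|\hat U_n|^2+|\partial_K\hat U_n|^2\big)\,dK,
$$
in which the derivative is taken on $k\neq0$. Thus $\hat U_n$ may jump at $k=0$.

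Let $\Xi_i$ be $\ep^{-1}\mathcal M(u_*)\partial_iu(\mathbf p)$, written in the variables $(\zeta,v)=(\zeta,iw)$. Put $e_\pm=(1,\pm1)e^{\pm i\theta}$ and $\Upsilon_i=\big(\Re(e^{i\theta}\frac\chi{1+\kappa}E_i),0\big)$. Differentiating \eqref{residual} and using \eqref{lin}, we get, in the norm $\nm\cdot_\sharp$,
\begin{equation}\label{Xi}
\Xi_j=\tfrac12(E_je_++\bar E_je_-)+\tO(\ep),\qquad
\PP_0\Xi_j=-\frac{\ep^2}4\sum_i\partial_j\beta_i\,\Upsilon_i+O(\rr).
\end{equation}
Define the Hermitian matrices $\mathsf K_{ij}=-8\ep^{-2}\ip{\PP_0\Xi_j,\Xi_i}$ and $\mathsf G_{ij}=\ip{\sJ\Xi_j,\Xi_i}$. Let $\Pi$ be the orthogonal projection of $\mathbb C^{2N}$ onto the span of $(\mathbf 1,0)$ and $(0,\mathbf 1)$. Then
\begin{equation}\label{KG}
\mathsf K=\diag(2\mathsf K_1,-\mathsf K_2)+\tO(\ep^2),\quad \mathsf K\Pi=O(\ep^{-2}\rr),\quad \mathsf G=\tO(\ep),\quad\Pi\mathsf G\Pi=0 .
\end{equation}
The first and third relations follow from \eqref{LS}, \eqref{Xi} and Theorem~\ref{profile}. The second holds because $\beta$ is invariant under a common translation and a common phase rotation. For the fourth, note that the range of $\Pi$ corresponds to $\partial_\sigma u_*$ and $\partial_\theta u_*$. For both, $\zeta$ is odd and $v$ is even under \eqref{reflect}.

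\section{The exponentially long time existence of bound trains}\label{statement}

\begin{theorem}\label{main}
Let $N\ge2$ and $s\ge4$. There are $c,C,\ep_0>0$ such that the following holds for $0<\ep\le\ep_0$. Let $u_*$ and $\sigma_1<\dots<\sigma_N$ be given by Theorem~\ref{profile}, and let $T=e^{c/\ep}$. Then the water wave equation $\Phi(u)=0$ has a solution $u\in C^1([0,T];H^s(\mathbb R))$ with
\begin{equation}\label{close}
\sup_{0\le t\le T}\nm{u(t)-u_*(t)}_{H^s}\le e^{-c/\ep}.
\end{equation}
Its surface is a graph $y=\eta(x,t)$, and for all $x\in\mathbb R$ and $0\le t\le T$,
\begin{equation}\label{shape}
\Big|\eta(x,t)-\ep\sum_{j=1}^N(-1)^jG\big(\ep(x-t/2)-\sigma_j\big)\cos(x-\omega t)\Big|\le C\ep^2\ell^C .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{spacing}, neighboring groups are at the physical distance $(\ell+3\log\ell+O(1))/(\sqrt2\ep)$. Every nonzero decaying solution of $\mathcal F_0(A)=0$ is a single soliton. So the NLS has no such rigid train, and the term $\ep I$ in \eqref{W} is essential. Scaling gives the same result for any carrier wave number and any positive gravity.
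\end{remark}

\begin{remark}
These solutions have Sobolev norm of order $\ep^{1/2}$. For data of this size, the general theory \cite{zheng} and the NLS approximation \cite{tw,it} reach times of order $\ep^{-2}$.
\end{remark}

\begin{remark}
The initial data are selected by the proof. We claim neither that the train is stable nor that an exactly periodic train exists. Our solitons are well separated. The overlapping, oscillating pairs computed in \cite{kdd,ge} lie in a different regime, which we do not treat.
\end{remark}

\section{The proof of Theorem~\ref{main}}\label{proof}

\subsection{The main components in the proof}
For a pair $U=(\zeta,w)$ of functions of $\al$, let $\nm U_s=\nm\zeta_{H^s}+\nm w_{H^{s+1/2}}$. We write $|U|_s$ and $\nm U_{2,s}$ for the $L^\infty$ and $L^2$ norms of $\nm{U(t)}_s$ on $[0,T]$. Throughout, $T\ge1/\ep$, so that constants and powers of $1/\ep$ can be absorbed into powers of $T$. For an operator \eqref{L} with real coefficients, let
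$$
\delta_s=\sup_{[0,T]}\big(\nm{b-b_*}_{H^s}+\nm{a-a_*}_{H^s}+\nm{(a-a_*)_t}_{H^1}\big).
$$

\begin{proposition}\label{energy}
1. If $U$ is a profile with $\nm U_\sharp<\infty$, then
$$
\nm{\ip k^2U}=\tO\big(\nm U+\ep^{-1}\nm{\PP_\mu U}_\sharp\big).
$$
2. For each integer $s\ge3$ there is $C$ such that, if $\delta_5\le T^{-C}$, then
$$
|U|_s\le T^C(\mathcal D_s+\delta_{s+2}\mathcal D_3),\qquad
\mathcal D_s=\nm{U(0)}_s+\nm{\LL U}_{2,s}+\nm{\ip\sigma^{-1}U}_{2,-7}.
$$
The same holds with $U(T)$ in place of $U(0)$.
\end{proposition}

\begin{proposition}\label{nomode}
Let $\ep$ be small, $0<|\mu|\le\nu/2$ and $\rr\le\ep^3\mu^2$. There is no profile $U$ with $\nm U_\sharp<\infty$ and
\begin{equation}\label{quasi}
\nm U=1,\qquad\nm{\PP_\mu U}_\sharp\le\ep^3\mu^2,\qquad|\ip{\sJ U,U}|\le\ep .
\end{equation}
\end{proposition}

\begin{proposition}\label{inverse}
For each integer $\bar s\ge8$ there is $C$ with the following property. If $\rr+\delta_8\le T^{-C}$, then for every $f$ the equation $\LL U=f$ has a solution on $[0,T]$ with
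$$
|U|_s\le T^C\big(|f|_s+\delta_{s+2}|f|_3\big),\qquad s=3,\dots,\bar s .
$$
\end{proposition}

The first two propositions serve to prove the third. We show now that the third implies the theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Psi(\mathsf h)=\Phi(u_*+\mathsf h)$ and $[\mathsf h]_j=|\mathsf h|_j+|\mathsf h_t|_j$. At $u=u_*+\mathsf h$ we use the operator $\LL$ with coefficients $b$ and $a^\circ$ from \eqref{ba} and \eqref{acirc}. The second coefficient contains no time derivative of $u$. So the Moser product estimates give $\delta_j\lesssim\rr+[\mathsf h]_{j+3}$ for $j\ge3$, when $\mathsf h$ is small in a fixed low norm.

Given $f=-\Psi(\mathsf h)$, take the solution $U$ from Proposition~\ref{inverse}, which we may assume real. Put $\mathsf k=\mathcal M(u)^{-1}U$, and use the equation to estimate $U_t$. By \eqref{lin}, \eqref{acirc} and the product estimates, there is an absolute integer $d\ge12$ for which the following holds. Let $s_1\ge\max(s,2d)$ be an integer and $\bar s=s_1+49d$. There is $L=T^C$ such that, if $\rr+[\mathsf h]_{s_1+d}\le L^{-1}$, then
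\begin{align*}
|f|_{\bar s+d}&\le L(1+[\mathsf h]_{\bar s+2d}),\\
[\mathsf k]_j&\le L\big(|f|_{j+d}+[\mathsf h]_{j+d}|f|_d\big)\qquad(d\le j\le\bar s),\\
|\Psi'(\mathsf h)\mathsf k-f|_{s_1}&\le L|f|_{s_1+d}[\mathsf k]_{s_1+d}.
\end{align*}
Here Proposition~\ref{inverse} is applied with top index $\bar s+d$. Moreover, on the set $[\mathsf h]_{s_1+d}\le L^{-1}$, the derivatives $\Psi'$ and $\Psi''$ are bounded by $L$ from $[\,\cdot\,]_{s_1+d}$ to $|\cdot|_{s_1}$.

Choose $c>0$ so small that $L^{100}\le\rr^{-1}$. Let $\Theta_0=\rr^{-1}$, $\Theta_{n+1}=\Theta_n^{5/4}$ and $\mathsf h_0=0$. Define $\mathsf h_{n+1}=\mathsf h_n+\mathcal S_n\mathsf k_n$, where $\mathcal S_n$ projects onto spatial frequencies at most $\Theta_n^{1/(16d)}$. We claim that
$$
|f_n|_{s_1}\le\Theta_n^{-1},\qquad[\mathsf h_n]_{\bar s+2d}\le\Theta_n,\qquad[\mathsf h_n]_{s_1+d}\le\sum_{j<n}\Theta_j^{-3/4}.
$$
For $n=0$ this follows from \eqref{residual}. Assume it for $n$, and write $\Theta=\Theta_n$. Then $|f_n|_{\bar s+d}+[\mathsf k_n]_{\bar s}\lesssim L^2\Theta$ and $[\mathsf k_n]_{s_1-d}\lesssim L\Theta^{-1}$. Interpolation gives
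$$
|f_n|_{s_1+d}+[\mathsf k_n]_{s_1+d}\lesssim L^2\Theta^{-23/25}.
$$
We also have $[\mathcal S_n\mathsf k_n]_{\bar s+2d}\lesssim L^2\Theta^{9/8}$ and $[(1-\mathcal S_n)\mathsf k_n]_{s_1+d}\lesssim L^2\Theta^{-2}$. By Taylor's formula,
$$
|f_{n+1}|_{s_1}\lesssim L^5\Theta^{-46/25}+L^3\Theta^{-2}.
$$
These bounds give the claim for $n+1$.

Thus $\mathsf h_n$ converges to some $\mathsf h$ with $\Psi(\mathsf h)=0$ and $[\mathsf h]_{s_1}\le\rr^{1/2}$. This proves \eqref{close}. Finally, $Y=\ep A_*\cos\theta+\tO(\ep^2)$ uniformly, while $X-\al$, $X_\al-1$ and $Y_\al$ are uniformly $\tO(\ep)$. So the surface is a graph, and \eqref{shape} holds.
\end{proof}

\subsection{The proof of Proposition~\ref{energy}}\

{\sf Step 1. A weighted energy inequality.}
There is a smooth function $\rho(\sigma)>0$ with
$$
|\partial_\al b_*|+|\partial_\al a_*|+|\partial_ta_*|\le\ep\rho,\qquad\int\rho\le C,\qquad|\rho^{(j)}|\le C_j\rho,\qquad\ip\sigma\rho=\tO(1).
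$$
To construct it, sum $\ep^{-1}\sup_\theta(|g|+|g_\sigma|)$ over the three functions $g$ on the left, and convolve with $Ce^{-\ip\sigma}$. The bounds follow from \eqref{coeff}.

Let $\LL U=f$ and $s\ge1$. The pair $(\tilde\zeta,\tilde w)=\partial_\al^sU$ satisfies
$$
\tilde\zeta_t+b\tilde\zeta_\al+(s+1)b_\al\tilde\zeta-|D|\tilde w=g_1,\qquad
\tilde w_t+b\tilde w_\al+sb_\al\tilde w+a\tilde\zeta=g_2 .
$$
Here $g-\partial_\al^sf$ consists of Leibniz terms. Each contains a derivative of $a$ or $b$, and is controlled in $\nm\cdot_0$ by $\nm U_{s-1/2}$. For a real weight $m(\sigma)$, set
$$
\mathcal E=\int ma|\tilde\zeta|^2\,d\al+\mathcal Q_m(\tilde w),\qquad \mathcal Q_m(w)=\Re\int m\,\bar w\,|D|w\,d\al .
$$
Suppose first that $\LL=\LL_*$. Let $\Gamma\le1$ bound $m_\al$, $\ip mb$ and $\ip m(a-1)$ in $W^{s+2,\infty}$, and put $\dot m=\ep(b-\frac12)m'$. We claim that
\begin{equation}\label{dE}
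\frac{d\mathcal E}{dt}=\int\Big(a\dot m+m\big(a_t+(ab)_\al-2(s+1)ab_\al\big)\Big)|\tilde\zeta|^2+\mathcal Q_{\dot m-2smb_\al}(\tilde w)+O(\mathcal R),
\end{equation}
where $\mathcal R=\big(\Gamma\nm U_{s-1/2}+\nm{\ip m\partial_\al^sf}_0\big)\nm U_s$. Indeed,
$$
\frac d{dt}\mathcal Q_m(\tilde w)=\mathcal Q_{m_t}(\tilde w)+\Re\ip{2m|D|\tilde w+[|D|,m]\tilde w,\tilde w_t}.
$$
Substitute the equation for $\tilde w_t$. The term $-2\Re\ip{m|D|\tilde w,a\tilde\zeta}$ cancels the cross term from $\int ma|\tilde\zeta|^2$. The first transport term is
$$
-2\Re\ip{m|D|\tilde w,b\tilde w_\al}=-\ip{[mb,\HH]\tilde w_\al,\tilde w_\al},
$$
and it is $O(\Gamma\nm{\tilde w}^2_{L^2})$ by \eqref{comm}. Since $[|D|,m]=m_\al\HH+\partial_\al[\HH,m]$, an integration by parts and \eqref{comm} give
$$
-\Re\ip{[|D|,m]\tilde w,b\tilde w_\al}=\mathcal Q_{bm_\al}(\tilde w)+O(\Gamma\nm{\tilde w}^2_{L^2}).
$$
The other terms with $[|D|,m]$, and those with $g$, are $O(\mathcal R)$. This proves \eqref{dE}.

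Now assume $m'\ge C_s\rho|m|$, with $C_s$ large. As $\dot m\le-\ep m'/4$, \eqref{dE} and \eqref{garding} yield
\begin{equation}\label{ghost}
\frac{d\mathcal E}{dt}+\frac\ep8\,(\inf m')\big(\nm{\tilde\zeta}_{L^2}^2+\nm{|D|^{1/2}\tilde w}_{L^2}^2\big)\lesssim\mathcal R .
\end{equation}

{\sf Step 2. Two choices of the weight.}
For part 1, take $s=2$ and let $m'=1+C_s\rho\ip m$, $m(0)=0$. Then $|m|\lesssim\ip\sigma$ and $\Gamma=\tO(\ep)$. Apply \eqref{ghost} to $e^{-i\mu t}(\zeta,-iv)$. For this function $\mathcal E$ has period $\tau$. Integrate over one period and divide by $\ep$. The term $\nm U_{3/2}$ is absorbed by interpolation between $\nm U_2$ and $\nm U_{L^2}$. This gives part 1, because the square of the profile norm is $\frac\ep\tau\int_0^\tau\!\int|U|^2\,d\al\,dt$.

For part 2, take $m=\exp(C_s\int_0^\sigma\rho)$, which is comparable to $1$. By \eqref{garding}, $\mathcal E+C\nm U_{s-1/2}^2$ is comparable to $\nm U_s^2$. For general coefficients, the computation of Step 1 has the additional error
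$$
O\big(\delta_3\nm U_s^2+\delta_{s+2}\nm U_1\nm U_s\big),
$$
by the product estimates. Integrate in time and use that $\delta_3T$ is small. We get
$$
|U|_s\lesssim T\big(|U|_{s-1/2}+\mathcal D_s+\delta_{s+2}|U|_1\big),
$$
and then, by interpolation,
\begin{equation}\label{highlow}
|U|_s\le T^C\big(|U|_0+\mathcal D_s+\delta_{s+2}|U|_1\big).
\end{equation}

The group of the flat system, with $b=0$ and $a=1$, has norm $O(\ip t)$ for $\nm\cdot_0$. Since $\ip\sigma b_*$ and $\ip\sigma(a_*-1)$ are bounded with their derivatives, Duhamel's formula gives
$$
|U|_0\le T^C\big(\mathcal D_3+\delta_3|U|_1+\nm{\ip\sigma^{-1}U}_{2,1}\big).
$$
The last norm is at most $T\mathcal D_3^{1/5}|U|_3^{4/5}$. So \eqref{highlow} with $s=3$ gives $|U|_3\le T^C\mathcal D_3$, and \eqref{highlow} then gives the general case. For the estimate from time $T$, use the weight $1/m$.\qed

\subsection{The proof of Proposition~\ref{nomode}}
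Put $\lambda=8\mu/\ep^2$. We first reduce $\PP_\mu$ to the linearized NLS. Superscripts $(1)$ and $(2)$ denote the two components of a pair.

\begin{lemma}\label{reduce}
There is an absolute $c_0>0$ such that the following holds with $h=\ep^{c_0}$. Let $0<|\mu|\le\nu/2$, $\nm U\le1$ and $\nm U_\sharp<\infty$. Assume that $F=\PP_\mu U$ satisfies $\nm F_\sharp=\tO(\ep^2)$.

If $|\mu|>3h$, then $\nm U=\oo$. If $|\mu|\le3h$, let
$$
z_\pm=\pm\chi v_{\pm1},\qquad f_\pm=\mp4\ep^{-2}\chi\big(\Omega F^{(1)}+F^{(2)}\big)_{\pm1}.
$$
Then, with errors in $L^2$,
\begin{gather}
U=z_+e_++z_-e_-+\oo,\label{U}\\
(-\partial_\sigma^2+2\pm\lambda-8A_*^2)z_\pm-4A_*^2z_\mp=f_\pm+(1+|\lambda|)\,\oo .\label{NLS}
\end{gather}
\end{lemma}

The lemma is proved in Steps 3 and 4.

{\sf Step 3. Removing the radiation.}
By part 1 of Proposition~\ref{energy}, $\ip k^2U=\tO(1)$. Hence $\ip\sigma BU=\tO(\ep)$, and the equation gives $\Omega U=\tO(1)$. So the part of $U$ where $|k|+|\Omega|>1/h$ is $\oo$.

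Let $\Delta=\det M=|k|-\Omega^2$, so that $\partial_\kappa\Delta=\sgn k-\Omega$. Let $\varrho$ be the minimum of $1$ and the distance from $(k,\Omega)$ to the three points $(0,0)$, $\pm(1,1)$. Then
\begin{equation}\label{geometry}
|\Delta|+|k|\gtrsim\varrho^2,\qquad|\Delta|+|\partial_\kappa\Delta|\gtrsim\varrho,\qquad
|\Delta(k,\Omega)|+|\Delta(k\pm1,\Omega\pm1)|\gtrsim\varrho .
\end{equation}
The first two inequalities are immediate. The third expresses the absence of three-wave resonances. For the upper sign, the difference of the two determinants is $-2\Omega$ if $k\ge0$, is $2(k-\Omega)$ if $-1\le k\le0$, and is $-2(\Omega+1)$ if $k\le-1$. So if both determinants are $O(x)$, then $(k,\Omega)$ is within $O(x)$ of $(0,0)$ or $(-1,-1)$. The lower sign follows by symmetry.

Note that $\Omega-k/2=\mu+\nu n$. We can therefore cover the set of $(n,\kappa)$ where $\varrho\ge h$ and $|k|+|\Omega|\le1/h$ by $h^{-C}$ intervals in $\kappa$ of length $h^4$. Fix one of them, and let $\chi_1(\kappa)$ be a cutoff equal to $1$ on it and supported in its double. On the double, $\Delta$ varies by $O(h^3)$. We have
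$$
\Delta\,\chi_1\hat U_n=g:=\chi_1\adj(M)\,(\hat F-\widehat{BU})_n .
$$
If $|\Delta|\ge h^{5/2}$ on the double, then $\chi_1U_n=\tO(h^{-C}\ep)$.

Otherwise, \eqref{geometry} shows that on the double $k\ne0$, $|\partial_\kappa\Delta|\gtrsim h$, and the determinants of the harmonics $n\pm1$ have size $\gtrsim h$. The last fact gives $\chi_1U_{n\pm1}=\tO(h^{-C}\ep)$, as in the first case.

Let $\kappa_0$ be the point of the closed double at which $|\Delta|$ is least. Then $|\Delta|\gtrsim h|\kappa-\kappa_0|$. Moreover $g(\kappa_0)=0$. This is clear if $\kappa_0$ is an endpoint. If it is a zero of $\Delta$, it follows from $g\in H^1$ and $g/\Delta\in L^2$. Hardy's inequality \eqref{hardy}, with $\partial_\kappa=\ep^{-1}\partial_K$, now gives
$$
\nm{\chi_1U_n}\lesssim h^{-C}\big(\tO(\ep)+\ep^{-1}\nm{\chi_1(\sigma BU)_n}\big).
$$
By \eqref{coeff}, the part of $(BU)_n$ of order $\ep$ involves only $U_{n\pm1}$. Commuting $\chi_1$ with $\sigma A_*$ costs $\tO(h^{-4}\ep)$. So the right side is $\tO(h^{-C}\ep)$.

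Sum over the intervals and choose $c_0$ small. We conclude that the part of $U$ where $\varrho\ge h$ is $\oo$. On the other hand, $\varrho<h$ forces $|n|\le1$, $|\kappa|\le h$ and $|\mu|\le3h$. This proves the first assertion of the lemma.

{\sf Step 4. The mean flow and the carrier.}
Let $|\mu|\le3h$. The equations for the harmonic $n=0$ are
\begin{equation}\label{zero}
\zeta_0-\Omega v_0=F_0^{(1)}-(BU)_0^{(1)}=:g_1,\qquad
-\Omega\zeta_0+|\kappa|v_0=F_0^{(2)}-\kappa(b_*\zeta)_0=:g_2 .
\end{equation}
Thus $\Delta v_0=\Omega g_1+g_2$. Multiply this by $\chi(\kappa/8h)$. On the support of the cutoff $|\Omega|+|\kappa|\lesssim h$. So on each half line $\pm\kappa>0$, the $\kappa$-derivative of the right side has $L^2(dK)$ norm $\tO(h+\ep/h)=\oo$. On each half line $\Delta$ has one zero $\kappa_\pm=O(\mu^2)$ in this support, and $|\Delta|\ge\frac12|\kappa-\kappa_\pm|$ there. Hardy's inequality and Step 3 give $v_0=\oo$.

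The first row of the equation now gives $\zeta_0=\oo$ and $\zeta_{\pm1}=\pm v_{\pm1}+\oo$. This proves \eqref{U}. By interpolation, its error remains $\oo$ after multiplication by $\ip k$. Step 3 also gives $\kappa z_\pm=\oo$.

Next we compute the harmonics $0$ and $2$ to order $\ep$. By \eqref{coeff}, for $|n-m|=1$ the leading part of $B$ sends $U_m$ to
\begin{equation}\label{B1}
\ep\big(A_*(kv_m-\zeta_m),\ k(A_*\zeta_m)\big)
\end{equation}
in the harmonic $n$. Here the first $k$ is $m+\kappa$ and the second is $n+\kappa$. By \eqref{U}, both $\chi g_1$ and $\chi g_2$ are therefore $\ep\oo$. As $v_0=\oo$, \eqref{zero} gives
$$
\nm{\chi\zeta_0}+\nm{\chi\kappa v_0}=(\ep+|\mu|)\,\oo .
$$
For $n=2$, the matrix $M$ is invertible on the support of $\chi$, and
$$
\chi U_2=-\ep\begin{pmatrix}1&-2\\-2&2\end{pmatrix}^{-1}\begin{pmatrix}0\\2A_*z_+\end{pmatrix}+\ep\oo=\ep A_*z_+\begin{pmatrix}2\\1\end{pmatrix}+\ep\oo .
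$$

For $n=1$ we have exactly
$$
\Delta z_+=-\tfrac14\ep^2f_+-\chi\big(\Omega(BU)^{(1)}+(BU)^{(2)}\big)_1 .
$$
In the last term we may move $\chi$ onto $U_0$ and $U_2$ at the cost $\ep^2\oo$, because these harmonics are $\oo$. Up to errors $\ep^2\oo$, the contributions to $\chi(\Omega(BU)^{(1)}+(BU)^{(2)})_1$ are as follows.
\begin{itemize}
\item By \eqref{B1}, $U_0$ contributes $\ep|\mu|\oo$, and $U_2$ contributes $2\ep^2A_*^2z_+$.
\item By \eqref{coeff}, $U_1$ contributes $(2-1-1)\ep^2A_*^2z_+=0$.
\item By \eqref{coeff}, $U_{-1}$ contributes $(-1+1+1)\ep^2A_*^2z_-$.
\end{itemize}
The terms with $a^\flat$, $b^\flat$ and $U_3$ belong to the error. Finally, for $n=1$,
$$
-4\ep^{-2}\Delta=K^2+(2+\lambda)\big(1+\tfrac\kappa2+\tfrac\mu2+\tfrac{\ep^2}8\big).
$$
This proves \eqref{NLS} for $z_+$. The equation for $z_-$ follows by the symmetry $(\zeta,v,\mu)\mapsto(\bar\zeta,-\bar v,-\mu)$. Lemma~\ref{reduce} is proved.

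In terms of $\sx=z_++z_-$, $\sy=z_+-z_-$ and the operators $\mathbf L_\pm$ of Appendix~\ref{iden}, equation \eqref{NLS} reads
\begin{equation}\label{xy}
\mathbf L_+\sx+\lambda\sy=f_++f_-+(1+|\lambda|)\oo,\qquad \mathbf L_-\sy+\lambda\sx=f_+-f_-+(1+|\lambda|)\oo .
\end{equation}
For two profiles $U,\tilde U$ of the form $z_+e_++z_-e_-$,
\begin{equation}\label{krein}
\ip{\sJ U,\tilde U}=2\ip{z_+,\tilde z_+}-2\ip{z_-,\tilde z_-}=\ip{\sx,\tilde\sy}+\ip{\sy,\tilde\sx}.
\end{equation}

{\sf Step 5. Frequencies that are not small.}
Suppose that \eqref{quasi} holds along a sequence $\ep\to0$. By the lemma, $|\mu|\le3h$ and $f_\pm=\oo$. By \eqref{U} and \eqref{krein}, $\nm{z_\pm}^2\to\frac14$. By symmetry, and after passing to a subsequence, we may assume $0<\lambda\to\lambda_\infty\in[0,\infty]$.

If $\lambda_\infty=\infty$, then \eqref{NLS} gives $z_+\to0$, a contradiction.

Let $0<\lambda_\infty<\infty$. Then $z_\pm$ is bounded in $H^2$. Along a subsequence, $z_\pm(\cdot+\sigma_j)$ converges weakly in $H^2$ to some $z_\pm^j$, and
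$$
L_+\sx^j+\lambda_\infty\sy^j=0,\qquad L_-\sy^j+\lambda_\infty\sx^j=0 .
$$
Since $z_+=(2+\lambda-\partial_\sigma^2)^{-1}(A_*^2(8z_++4z_-))+\oo$, we have $\sum_j\nm{z_+^j}^2=\frac14$. By weak lower semicontinuity, $\sum_j\nm{z_-^j}^2\le\frac14$. Therefore
$$
\sum_j\ip{L_-\sy^j,\sy^j}=-\lambda_\infty\sum_j\big(\nm{z_+^j}^2-\nm{z_-^j}^2\big)\le0 .
$$
As $L_-\ge0$, we get $L_-\sy^j=0$. Then $\sx^j=0$, and then $\sy^j=0$. This contradicts $\sum\nm{z^j_+}^2=\frac14$.

{\sf Step 6. The slow oscillations of the train.}
It remains to treat $\lambda\to0$. Let $\mathfrak e$ denote a quantity of size $O(\lambda)+\oo$. Write
$$
U=\Xi_c+U^\perp,\qquad\Xi_c=\sum c_i\Xi_i,\qquad\ip{U^\perp,\Upsilon_i}=0\ \text{ for all }i.
$$
By \eqref{Xi} this is possible, with $c=(c',c'')\in\mathbb C^N\times\mathbb C^N$ bounded. The functions $\sx,\sy$ of $\Xi_c$ are, up to $\tO(\ep)$,
$$
\sx_c=-\sum(-1)^jc_j'G_j',\qquad\sy_c=i\sum(-1)^jc''_jG_j .
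$$
Let $\mathsf g_i=\sum_jc_j\partial_j\beta_i$ and $\varsigma=\nm{U^\perp}+\lambda+|\mathsf g|$. By \eqref{Xi} and \eqref{quasi},
$$
\PP_\mu U^\perp=\mu\sJ\Xi_c+\frac{\ep^2}4\sum\mathsf g_i\Upsilon_i+O(\ep^3\mu^2).
$$
So Lemma~\ref{reduce} applies to $U^\perp/\varsigma$. By \eqref{xy}, the functions $\sx,\sy$ of $U^\perp$ satisfy
$$
\mathbf L_+\sx=-\lambda\sy_c-\sx_{\mathsf g}+\mathfrak e\varsigma,\qquad
\mathbf L_-\sy=-\lambda\sx_c-\sy_{\mathsf g}+\mathfrak e\varsigma .
$$
The orthogonality conditions say that $\ip{\sx,G_j'}$ and $\ip{\sy,G_j}$ are $\oo\varsigma$.

Pair the two equations with $G_j'$ and $G_j$ respectively. This gives $\mathsf g=\mathfrak e\varsigma$. Then \eqref{coercive} gives $\nm{U^\perp}\lesssim\lambda+\mathfrak e\varsigma$. Hence $\varsigma\lesssim\lambda$, and $|c|$ is comparable to $1$. A second use of \eqref{coercive}, with \eqref{Lpm}, yields
$$
\sx=\frac{i\lambda}4\sum(-1)^jc_j''\big(G_j+(\sigma-\sigma_j)G_j'\big)+\mathfrak e\lambda,\qquad
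\sy=-\frac\lambda2\sum(-1)^jc_j'(\sigma-\sigma_j)G_j+\mathfrak e\lambda .
$$
By \eqref{krein} and $\int G^2=\sqrt2$,
\begin{equation}\label{mass}
\ip{\sJ U^\perp,\Xi_i}=-\lambda(\mathsf Mc)_i+\mathfrak e\lambda,\qquad\mathsf M=\frac{\sqrt2}8\diag(2\,\mathrm{Id},-\mathrm{Id}).
\end{equation}
Now pair $\PP_\mu U$ with $\Xi_i$. By \eqref{Xi} and orthogonality, $\ip{U^\perp,\PP_0\Xi_i}=O(\rr)$. We obtain
\begin{equation}\label{finite}
\mathsf Kc+\lambda\mathsf Gc-\lambda^2\mathsf Mc=\mathfrak e\lambda^2 .
\end{equation}
We distinguish three cases, and use \eqref{KG} in each.

\emph{Case 1: $\lambda\ge\ep^{1/3}$.} Dividing \eqref{finite} by $\lambda^2$ gives $\mathsf Mc\to0$. This is impossible.

\emph{Case 2: $\ep^{2/3}\le\lambda<\ep^{1/3}$.} Here $\mathfrak e=\oo$. With $x=\sqrt2\lambda^2/8$, equation \eqref{finite} becomes
$$
(\mathsf K_1-x)c'=x\,\oo,\qquad(\mathsf K_2-x)c''=x\,\oo .
$$
By \eqref{mass}, $\ip{\sJ U,U}=-2\lambda(\ip{\mathsf Mc,c}+\oo)$. So \eqref{quasi} gives $|c''|^2=2|c'|^2+\oo$, and both $c'$ and $c''$ have size comparable to $1$. Thus $x$ is within $x\,\oo$ of a nonzero eigenvalue of $\mathsf K_1$, and also of a nonzero eigenvalue of $\mathsf K_2$. This contradicts Theorem~\ref{profile}.

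\emph{Case 3: $\lambda<\ep^{2/3}$.} On the kernel of $\Pi$, the inverse of $(1-\Pi)\mathsf K$ is $\tO(\ep^{-1})$. So \eqref{finite} gives
$$
(1-\Pi)c=\tO(\lambda+\lambda^2/\ep)=\oo .
$$
Apply $\Pi$ to \eqref{finite}. We have $\Pi\mathsf Kc=O(\ep^{-2}\rr)=\lambda^2\oo$. Since $\Pi\mathsf G\Pi=0$, we also have $\lambda\Pi\mathsf Gc=\tO(\ep\lambda^2+\lambda^3)=\lambda^2\oo$. Hence $\mathsf M\Pi c=\oo$, and $c\to0$. This is again impossible.\qed

\subsection{The proof of Proposition~\ref{inverse}}
The Cauchy problem for $\LL$ is solvable in both time directions, by the energy estimate \eqref{dE} with $m=1$.

{\sf Step 7. The dual estimate.}
Let $g$ be smooth and compactly supported, $\LL V=g$ and $V(T)=0$. We show that
\begin{equation}\label{dual}
\nm V_{L^2([0,T]\times\mathbb R)}\le T^C\big(\nm{\ip\sigma g}_{2,6}+\nm{V(0)}_{-\bar s-1/2}\big).
\end{equation}
Suppose that the left side is $1$ and the parenthesis is at most $T^{-C}$. We derive a contradiction for large $C$. Below, the exponents $C_1$ and $\vartheta>0$ do not depend on $C$.

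Part 2 of Proposition~\ref{energy} gives $|V|_6\le T^{C_1}$. Apply it again to $\varphi V$, with $\varphi=\Lambda\tanh(\sigma/\Lambda)$. By \eqref{comm}, $\nm{[\LL,\varphi]V}_6\lesssim\nm V_6$, uniformly in $\Lambda\ge1$. Letting $\Lambda\to\infty$, we get
$$
|\ip\sigma V|_6\le T^{C_1}.
$$
By interpolation, $\nm{V(0)}_5\le T^{C_1-\vartheta C}$. The function $V_1=V-\chi(t)V(0)$ vanishes at $t=0$ and at $t=T$. Since $\delta_8\le T^{-C}$, it satisfies $\nm{\LL_*V_1}_{2,4}\le T^{C_1-\vartheta C}$.

To recover the weight, let $V_2=\chi_\Lambda V_1$, with $\chi_\Lambda=\chi(\sigma/\Lambda)$. We have
$$
\sigma[|D|,\chi_\Lambda]=[|D|,\chi_\Lambda]\sigma-\ep[\HH,\chi_\Lambda].
$$
The first commutator on the right is $O(\Lambda^{-1})$ on $H^4$, by \eqref{comm}. The kernel of the second has $L^2$ norm $O(\Lambda^{-1/2})$ in its first variable, uniformly in the second. So that operator is $O(\Lambda^{-1/2})$ from $L^1$ to $L^2$, and its derivatives are covered by \eqref{comm}. The remaining terms in $[\LL_*,\chi_\Lambda]$ are multiplications by functions of size $O(\Lambda^{-1})$. Thus
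$$
\nm{\ip\sigma\LL_*V_2}_{2,4}\le T^{C_1}\big(\Lambda T^{-\vartheta C}+\Lambda^{-1/2}\big).
$$
Take $\Lambda$ to be a large power of $T$, and then take $C$ large. The right side is then at most $T^{-20}$, and the $L^2$ norm of $V_2$ lies in $[\frac12,2]$.

Extend $V_2$ by zero outside $[0,T]$, write it in the variables $(\zeta,v)$, and define the profiles
$$
U_\mu(t,\al)=\sum_{j\in\mathbb Z}e^{i\mu(t+j\tau)}V_2(t+j\tau,\al+j\tau/2),\qquad F_\mu=\PP_\mu U_\mu .
$$
By the definition of $\PP_\mu$, the profile $F_\mu$ is obtained in the same way from $\LL_*V_2$. The sums have $O(T)$ nonzero terms. Hence, for every $\mu$,
$$
\nm{U_\mu}+T^{-1}\nm{\partial_\mu U_\mu}\lesssim(\ep T)^{1/2},\qquad
\nm{F_\mu}_\sharp+T^{-1}\nm{\partial_\mu F_\mu}\lesssim\ep^{1/2}T^{-19}.
$$
By Parseval's identity, $\int_{-\nu/2}^{\nu/2}\nm{U_\mu}^2d\mu$ is comparable to $\ep$. So there is $\mu$ with $T^{-1}\lesssim|\mu|\le\nu/2$ and $\nm{U_\mu}^2\gtrsim\ep$.

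Differentiate $\PP_\mu U_\mu=F_\mu$ in $\mu$ and pair with $U_\mu$. Since $\PP_\mu$ is symmetric,
$$
\ip{\sJ U_\mu,U_\mu}=\ip{\partial_\mu U_\mu,F_\mu}-\ip{\partial_\mu F_\mu,U_\mu}=O(\ep T^{-17}).
$$
We have $\ep^3\mu^2\gtrsim T^{-5}$ and $\rr\le T^{-C}$. So $U_\mu/\nm{U_\mu}$ satisfies \eqref{quasi}, contrary to Proposition~\ref{nomode}. This proves \eqref{dual}.

{\sf Step 8. Duality.}
Let $\varpi(U,\tilde U)=\int(\zeta\tilde w-w\tilde\zeta)\,d\al$. This form puts the norms $\nm\cdot_s$ and $\nm\cdot_{-s-1/2}$ in duality. By \eqref{L},
$$
\frac d{dt}\varpi(U,V)=\varpi(\LL U,V)+\varpi(U,\LL V).
$$
For $V$ as in Step 7, the linear functional $(g,V(0))\mapsto-\int_0^T\varpi(f,V)\,dt$ is bounded by \eqref{dual}. The Hahn--Banach theorem gives $\tilde U$ and $U^0$ with
$$
\nm{\ip\sigma^{-1}\tilde U}_{2,-7}+\nm{U^0}_{\bar s}\le T^C|f|_0,\qquad
-\int_0^T\varpi(f,V)\,dt=\int_0^T\varpi(\tilde U,g)\,dt+\varpi(U^0,V(0)).
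$$
Let $U$ solve $\LL U=f$ with $U(0)=U^0$. Then the last identity also holds with $U$ in place of $\tilde U$. As $g$ is arbitrary, $U=\tilde U$. Part 2 of Proposition~\ref{energy} now gives the stated bounds. This proves Proposition~\ref{inverse}, and completes the proof of Theorem~\ref{main}.\qed

\appendix

\section{Equations and identities}\label{iden}

\subsection{The linearization}
We use the good unknowns of the linearized problem, cf. \cite{hit}, and keep the terms that appear when $\Phi(u)\ne0$. For a variation $\dot u$, put
$$
\xi=\dot Z/Z_\al,\qquad q=\dot Q-R\dot Z,\qquad\mathcal M(u)\dot u=(\zeta,w)=(J\Im\xi,\Re q).
$$
The functions $\xi$ and $q$ are holomorphic. So $\mathcal M(u)$ is inverted by $\xi=(\HH+i)(\zeta/J)$ and $q=(1-i\HH)w$. Define
\begin{equation}\label{ba}
b=\Re\frac{\bar R-Z_t}{Z_\al},\qquad a=-\frac{\Im P}J,\qquad P=R_tZ_\al-R_\al Z_t+\bar RR_\al-iZ_\al .
\end{equation}
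Then $(\bar R-Z_t)/Z_\al=b-i\Phi_1/J$ and $\Re P=\partial_\al\Phi_2$. Using $\dot R=q_\al/Z_\al+\xi R_\al$, we compute
$$
\dot\Phi_1=\zeta_t+\partial_\al\Im\big(q+\dot Z(R-\bar Z_t)\big),\qquad
\dot\Phi_2=\Re\Big(q_t+\frac{\bar R-Z_t}{Z_\al}q_\al+\xi P\Big).
$$
Since $\Im q_\al=-|D|w$, this says
\begin{equation}\label{lin}
\Phi'(u)\dot u=\LL(\zeta,w)+\big((\Phi_1\Re\xi)_\al,\ \ \Re\xi\,\partial_\al\Phi_2-J^{-1}\Phi_1|D|w\big).
\end{equation}
The function $Q_t-RZ_t$ is holomorphic. Its real part is $\Phi_2-\frac12|R|^2-Y$, and its derivative is $R_tZ_\al-R_\al Z_t$. It follows that
\begin{equation}\label{acirc}
a=a^\circ+J^{-1}|D|\Phi_2,\qquad Ja^\circ=1-\tfrac12|D||R|^2-\Im(\bar RR_\al).
\end{equation}
The quantity $Ja^\circ$ is the Taylor coefficient in the form of \cite{wu}. Replacing $a$ by $a^\circ$ in $\LL$ adds $(0,\Im\xi\,|D|\Phi_2)$ to the last term of \eqref{lin}.

\subsection{The linearized NLS}
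Let $L_+=-\partial_\sigma^2+2-12G^2$ and $L_-=-\partial_\sigma^2+2-4G^2$. Both have essential spectrum $[2,\infty)$. By direct computation and Sturm's theory,
\begin{equation}\label{Lpm}
\begin{gathered}
\ker L_+=\mathbb CG',\qquad\ker L_-=\mathbb CG,\qquad L_-\ge0,\\
L_+(G+\sigma G')=-4G,\qquad L_-(\sigma G)=-2G' .
\end{gathered}
\end{equation}
We write $\mathbf L_\pm$ for the same operators with $A_*^2$ in place of $G^2$.

\section{Basic inequalities}\label{ineq}

Uniformly for small $\ep$,
\begin{equation}\label{coercive}
\nm f_{H^2}\lesssim\nm{\mathbf L_+f}_{L^2}+\sum_j|\ip{f,G_j'}|,\qquad
\nm f_{H^2}\lesssim\nm{\mathbf L_-f}_{L^2}+\sum_j|\ip{f,G_j}|,
\end{equation}
and likewise $\nm f_{H^2}\lesssim\nm{\mathcal F_0'(A^{\mathbf p})f}_{L^2}+\sum_i|\Re\ip{f,E_i}|$. For one soliton these follow from \eqref{Lpm}. In general, use a partition of unity with one element for each soliton, whose derivatives are $O(1/\ell)$. The resulting errors are $o(1)\nm f_{H^1}$.

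We use the following extension of Calder\'on's commutator estimate, see \cite[Lemma 3.1]{dmp}. For integers $i,j\ge0$ with $i+j\ge1$,
\begin{equation}\label{comm}
\nm{\partial^i[\HH,g]\partial^jw}_{L^2}\lesssim\nm{\partial^{i+j}g}_{L^\infty}\nm w_{L^2}.
\end{equation}

The singular integral formula for $|D|$ gives $\Re(\bar w|D|w)\ge\frac12|D||w|^2$ pointwise. It also gives $\nm{|D|g}_{L^\infty}\lesssim\nm g_{W^{2,\infty}}$. Hence
\begin{equation}\label{garding}
\Re\int g\,\bar w\,|D|w\ge-C\nm g_{W^{2,\infty}}\nm w_{L^2}^2\qquad\text{if }g\ge0 .
\end{equation}

Finally, if $g$ is in $H^1$ of an interval and vanishes at a point $\kappa_0$ of its closure, Hardy's inequality states that
\begin{equation}\label{hardy}
\nm{g/(\kappa-\kappa_0)}_{L^2}\le2\nm{g'}_{L^2}.
\end{equation}

\end{document}
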